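\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\qP}{\mathbf{P}}
\newcommand{\qE}{\mathbf{E}}
\newcommand{\rP}{\mathrm{P}}
\newcommand{\rE}{\mathrm{E}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title{Phase segregation and bottlenecks in the corner growth model with sitewise disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the totally asymmetric simple exclusion process whose bonds carry i.i.d.\ random rates. Equivalently, this is the corner growth model whose exponential weights have a random parameter on each diagonal. No exact solution is known, and the flux is constant on an interval of densities. We prove the phase segregation predicted by Tripathy and Barma: no translation invariant stationary state has a density inside this interval, and the process started from such a density converges to a mixture of the two stationary states at its endpoints. When the slowest rate has positive probability, we find the exact logarithmic corrections to the maximal current and to the last-passage time, and an essential singularity in the annealed left tail rate. We also show that geodesics wander a distance $n/\log^2 n$ in logarithmic average, and we identify the constant.
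\end{abstract}

\noindent\textbf{Keywords:} corner growth model; TASEP; site disorder; phase segregation; Lifshitz tails; large deviations

\noindent\textbf{AMS MSC:} 60K35; 60K37.

\section{Introduction}

Attach a nonnegative weight $W(i,j)$ to each point of $\mathbb{N}^2$, and let $G(m,n)$ be the largest total weight of an up-right path from $(1,1)$ to $(m,n)$. A maximizing path is a geodesic, and the growing set $\{G\le t\}$ is the corner growth model. For independent exponential weights, this set encodes a totally asymmetric simple exclusion process (TASEP). Place particle $i$ at site $1-i$ and let particles jump one step to the right onto vacant sites. If the rate of the $j$th jump of particle $i$ is the parameter of $W(i,j)$, then this jump takes place at time $G(i,j)$. When all rates equal one, $G(n,n)\sim 4n$ \cite{Rost}, with fluctuations of order $n^{1/3}$ \cite{Joh}.

Random rates can be carried by the particles, by the holes or by the lattice. The first two choices combine into the rates $a_i+b_j$, for which the model remains exactly solvable. Slow particles or holes can create linear pieces in the shape function, and this transition can be read off from explicit product measures \cite{BFL,SK,Em,EJS}. Emrah and Janjigian \cite{EJ} computed the quenched and annealed right tail rate functions of that model. They also found annealed left tail deviations at speed $n$, produced by changing order $n$ many parameters.

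We take up the third choice. The bond $(x,x+1)$ has a random rate $r_x$, so that $W(i,j)$ has parameter $r_{j-i}$. The nontrivial stationary measures are not known in closed form. On the basis of simulations and mean field theory, Tripathy and Barma \cite{TB} predicted that the flux is constant on an interval $[\rho_c,1-\rho_c]$ of densities, and that in this interval the system separates into regions of density $\rho_c$ and $1-\rho_c$. Krug \cite{Krug} attributed this to rare long stretches of slow bonds. He predicted logarithmic corrections, and a coarsening length that is linear in time up to a logarithmic factor. The proposal that the longest slow stretch alone determines the current is known as the single bottleneck approximation \cite{GS}.

The rigorous results concern the hydrodynamic scale. Sepp\"al\"ainen \cite{Sep} proved a hydrodynamic limit with a concave flux. Bahadoran, Guiol, Ravishankar and Saada \cite{BGRS} showed that the extremal translation invariant stationary states are indexed by a closed set of densities, off which the flux is affine. Their argument does not identify this set. Bahadoran and Bodineau \cite{BB} proved that the flux has a plateau for dilute disorder, under a hypothesis on currents in finite boxes. They report that Sly obtained the plateau for general disorder in an unpublished note. A plateau does not by itself exclude a homogeneous stationary state at each of its densities. To our knowledge, segregation and the logarithmic laws have remained open.

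This paper makes three contributions. First, we prove segregation for every nondegenerate i.i.d.\ law of rates bounded away from zero and infinity. In fact we characterize the densities of stationary states in terms of the flux, and we find the long time limit from every density. Second, when the slowest rate has positive probability, we prove the single bottleneck approximation with the exact constant. This gives the second order term of $G(n,n)$ and the order of the annealed left tail rate near the shape function. Third, we determine how far a geodesic travels to reach its bottleneck.

Segregation follows from counting how often second class particles overtake third class particles. This is a stationary counterpart of the microscopic concavity of \cite{BKS}. The logarithmic laws are analogous to Lifshitz tails for Brownian motion among obstacles \cite{Szn}, with the passage time per step in a strip playing the role of the principal eigenvalue. There is no spectral theory here. We rely instead on a comparison inequality which charges a path for each fast bond it crosses, and on fluctuation bounds for the homogeneous model.

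Section \ref{S2} defines the model and states the results. Section \ref{S3} proves the comparison inequality, and Section \ref{S4} treats stationary states. We estimate the capacity of strips in Section \ref{S5}, the left tail in Section \ref{S6} and geodesics in Section \ref{S7}. Two standard arguments are deferred to Appendix \ref{A}.

\medskip
\noindent\textbf{Notation.} Intervals of sites are intervals of integers, and $|I|$ is the cardinality of $I$. Positive constants $c$ and $C$ may change from line to line. They may depend on the law of the rates and on small parameters that have been fixed, but not on the realization of the rates.

\section{Model and results}\label{S2}

\subsection{Model}

Let $r=(r_x)_{x\in\Z}$ be i.i.d.\ and nondegenerate, with values in $[1,R]$ for some $R<\infty$. We choose the unit of time so that the essential infimum of $r_0$ is $1$, and we put $\mu_x=1/r_x$. Given $r$, the weights are independent and $W(i,j)$ is exponential with mean $\mu_{j-i}$. We write $\rP,\rE$ for the law of $r$, then $\qP,\qE$ for the quenched law given $r$, and $\mathbb{P},\mathbb{E}$ for the annealed law. By superadditivity, the shape function
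\[
\gamma(v)=\lim_{n\to\infty}\frac1n\,\mathbb{E}\,G\Big(\Big\lfloor \frac{(1-v)n}{2}\Big\rfloor,\Big\lfloor \frac{(1+v)n}{2}\Big\rfloor\Big),\qquad |v|<1,
\]
exists and is concave. It is even, and $\rE\mu_0\le\gamma\le2$. Set $\kappa=-\gamma'(0+)$.

The exclusion process $\eta_t\in\{0,1\}^{\Z}$ has an independent Poisson clock of rate $r_x$ on each bond $(x,x+1)$. When the clock rings, a particle at $x$ moves to $x+1$ if that site is vacant. The pair $(r,\eta_t)$ is a Feller process on the compact space $[1,R]^{\Z}\times\{0,1\}^{\Z}$.

A \emph{state} is a translation invariant probability measure on this space whose first marginal is $\rP$. It is \emph{stationary} if the dynamics preserve it. Under any state, the limit $\varrho(\eta)=\lim_{L} L^{-1}\sum_{x=1}^L\eta(x)$ exists almost surely. The state \emph{has density $\rho$} if $\varrho=\rho$ almost surely. We use the following case of the hydrodynamic limit, rewritten in our coordinates.

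\begin{prop}[\cite{Sep}]\label{Phydro}
Start from a state of density $\rho$. The number of jumps across the bond $(0,1)$ up to time $t$, divided by $t$, converges in probability to
\begin{equation}\label{Eflux}
f(\rho)=\inf_{|v|<1}\frac{1-(1-2\rho)v}{2\gamma(v)}.
\end{equation}
\end{prop}

The flux $f$ is concave and continuous. If $\rho$ lies in the interior of an interval on which $f$ is affine, let $[\rho_-,\rho_+]$ be the largest such interval. Otherwise call $\rho$ \emph{extreme} and put $\rho_\pm=\rho$. In both cases $\rho_-$ and $\rho_+$ are extreme.

\subsection{Results}

We first record the plateau. Its existence is due to Sly and, in the dilute case, to Bahadoran and Bodineau; see \cite{BB}. We include a short proof, for which we claim no priority.

\begin{prop}\label{Pplateau}
We have $\gamma(0)=2$ and $0<\rE(1-\mu_0)\le\kappa<2$. Moreover $f\le\frac14$, with equality exactly on $[\rho_c,1-\rho_c]$, where $\rho_c=\frac12-\frac\kappa4$.
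\end{prop}

Our first theorem describes the stationary states and their domains of attraction.

\begin{thm}\label{Tstates}
\begin{enumerate}
\item[(a)] A stationary state of density $\rho$ exists if and only if $\rho$ is extreme. It is then unique, and we denote it by $\nu_\rho$. Every stationary state is a mixture of the $\nu_\rho$.
\item[(b)] Start from any state of density $\rho$. As $t\to\infty$, the law of $(r,\eta_t)$ converges weakly to $\nu_\rho$ if $\rho$ is extreme, and otherwise to
\[
\frac{\rho_+-\rho}{\rho_+-\rho_-}\,\nu_{\rho_-}+\frac{\rho-\rho_-}{\rho_+-\rho_-}\,\nu_{\rho_+}.
\]
\end{enumerate}
\end{thm}

Uniqueness, and existence at extreme densities, are essentially contained in \cite{BGRS}. The new assertions are nonexistence and convergence. Combining them with Proposition \ref{Pplateau} gives segregation.

\begin{cor}\label{Cseg}
Let $\rho_c<\rho<1-\rho_c$. No stationary state has density $\rho$. From any state of density $\rho$, the law of $(r,\eta_t)$ converges to $\vartheta\nu_{\rho_c}+(1-\vartheta)\nu_{1-\rho_c}$, where $\vartheta=(1-\rho_c-\rho)/(1-2\rho_c)$.
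\end{cor}

For example, start from independent Bernoulli$(\rho)$ occupation variables. The state is ergodic at each time, so the corollary describes spatial frequencies in almost every environment. As $t\to\infty$ and then $L\to\infty$, a fraction $\vartheta$ of all windows of length $L$ has density close to $\rho_c$, and the rest have density close to $1-\rho_c$.

We do not exclude further affine pieces of $f$ outside the plateau. They would correspond to corners of $\gamma$ away from the origin. For i.i.d.\ weights, differentiability of the shape function is treated in \cite{JRS}.

In the remaining theorems we assume that
\begin{equation}\label{Eatom}
p=\rP(r_0=1)>0,\qquad\text{and we put}\quad\beta=\log(1/p)\in(0,\infty).
\end{equation}
This covers the two-valued disorder of \cite{TB}. Let $J_N$ be the stationary current of the open TASEP on the sites $2,\dots,N$, with entry rate $r_1$, bulk rates $r_2,\dots,r_{N-1}$ and exit rate $r_N$.

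\begin{thm}\label{Tbottle}
Assume \eqref{Eatom}. Almost surely,
\begin{align}
J_N&=\frac14+(1+o(1))\,\frac{3\beta}{8\log N},\label{EJN}\\
G(n,n)&=4n-(1+o(1))\,\frac{6\beta n}{\log n}.\label{EGn}
\end{align}
\end{thm}

The longest run of rate one bonds among the first $N$ has length $\ell\sim\beta^{-1}\log N$. In isolation it carries the current $\frac14+\frac{3}{8\ell}+O(\ell^{-2})$. Thus \eqref{EJN} says that, to this order, no other arrangement of bonds obstructs the flow more.

In the annealed model, $G(n,n)$ can be lowered by removing all bottlenecks of a given length. Since these are exponentially rare, the cost is very small. Let $\mathbb{I}^-(\eps)$ and $\mathbb{I}^+(\eps)$ be the $\liminf$ and $\limsup$, as $n\to\infty$, of $-n^{-1}\log\mathbb{P}(G(n,n)\le(4-\eps)n)$.

\begin{thm}\label{Tleft}
Assume \eqref{Eatom}. As $\eps\downarrow0$, $\ \mathbb{I}^\pm(\eps)=\exp\{-(6\beta+o(1))/\eps\}$.
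\end{thm}

Finally, let $D_n$ be the maximum of $|j-i|$ over the geodesic from $(1,1)$ to $(n,n)$.

\begin{thm}\label{Twander}
Assume \eqref{Eatom}. Almost surely, $D_n=n^{1-o(1)}$, $D_n=o(n/\log n)$, and
\begin{equation}\label{Esum}
\lim_{N\to\infty}\frac1{\log N}\sum_{n=2}^N\frac1n\cdot\frac{D_n}{n/\log^2n}=\frac{3\beta}{\kappa}=\frac{3\beta}{2(1-2\rho_c)}.
\end{equation}
\end{thm}

The constant ties the wandering of geodesics to the width of the plateau. The scale $n/\log^2n$ is obtained only in logarithmic average. We expect $D_n\log^2n/n$ to be tight in $(0,\infty)$, but we have not proved this.

\section{Comparison with the homogeneous model}\label{S3}

We use the coordinates $(x,k)=(j-i,i+j-2)$, and call $x$ the \emph{column} and $k$ the \emph{level}. Extend the lattice to all $(x,k)$ with $x+k$ even. Paths take steps $(\pm1,1)$, and $W(x,k)=\mu_xY(x,k)$ with $Y$ i.i.d.\ exponential of mean one. From now on the weight of a path excludes its first vertex, so that weights add under concatenation.

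For an interval $I$ of columns, let $T_I(u,v)$ be the largest weight of a path in $I$ from $u$ to $v$. Let $m_I(x,y;k)$ be its quenched mean when $u$ is in column $x$ and $v$ is in column $y$, $k$ levels higher. We omit $I$ when $I=\Z$. For even $k$, put $T_k=T((0,0),(0,k))$, so that $G(n,n)=W(0,0)+T_{2n-2}$. By superadditivity, $\rE\,m(0,x;k)\le k\gamma(x/k)$ for $|x|<k$, with asymptotic equality in each direction.

For finite $I$ with $|I|\ge2$ and even $k$, let $X_I(k)$ be the largest weight of a $k$-step path in $I$ that starts at level $0$. Define
\[
\lambda(I)=\lim_{k\to\infty}\frac{\qE X_I(k)}k=\inf_{k}\frac{\qE X_I(k)}k.
\]
This is nondecreasing in $I$ and in each $\mu_x$. Lemma \ref{LA1} shows that
\begin{gather}
|m_I(x,y;k)-m_I(y,x;k)|\le1,\qquad m_I(x,y;k)\le\lambda(I)k+1,\label{Emup}\\
\lambda(I)k-8|I|\le m_I(x,x;k)\le\lambda(I)k,\label{Emlow}
\end{gather}
and that $J_N=1/(2\lambda([1,N]))$. If all rates in $I$ equal one and $|I|=\ell$, then
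\begin{equation}\label{Elam}
\lambda(I)=\lambda_\ell:=2-\frac3{\ell+1}.
\end{equation}
In particular, $\lambda(I)<2$ for all rates.

We need three known estimates. A superscript $\circ$ refers to the homogeneous weights $Y$, which dominate $W$.

First, let $M$ be the largest weight in a fixed finite family of paths with at most $k$ steps. As a function of $Y$, it has a gradient with Euclidean norm at most $\sqrt k$ and entries at most $1$. The concentration inequality for exponential variables \cite{BL} gives
\begin{equation}\label{Econc}
\qP(|M-\qE M|\ge s)\le2\exp\{-c\min(s^2/k,s)\}.
\end{equation}
For $N$ such maxima, it follows that
\begin{equation}\label{Emax}
\qE\max_{i\le N}|M_i-\qE M_i|\le C\sqrt k\,\log(2N).
\end{equation}

Second, take the Lyapunov exponent formula \cite[Theorem 2.2]{EJ} with all parameters equal to $\frac12$ and $z=-\theta/2$. By supermultiplicativity, it bounds $\qE e^{\theta G^\circ(m,n)}$ by $((1+\theta)/(1-\theta))^{m+n}$. Hence, for $u,v$ that are $k$ levels apart,
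\begin{equation}\label{Emgf}
\qE e^{\theta T^\circ(u,v)}\le\exp\{(k+2)(2\theta+\theta^3)\},\qquad0<\theta\le\tfrac12.
\end{equation}
If $M^\circ$ is the maximum of $N$ such passage times, the choice $\theta=\frac12k^{-1/3}$ gives
\begin{equation}\label{Eplus}
\qE(M^\circ-2k)_+\le Ck^{1/3}\log(2N).
\end{equation}

Third, the homogeneous shape function is $k+\sqrt{k^2-x^2}$ \cite{Rost}. For $|x|\le k/2$, the mean passage time is within $Ck^{1/3}$ of it, by the Laguerre identity of \cite{Joh} and the tail bounds of \cite[Theorem 2]{LR}. Thus
\begin{equation}\label{Emean}
m^\circ(0,x;k)\le2k,\qquad\text{and}\qquad m^\circ(0,x;k)\ge2k-\frac{x^2}k-Ck^{1/3}\quad\text{if }|x|\le\frac k2.
\end{equation}

The next lemma is the comparison inequality.

\begin{lem}\label{Lcomp}
Let $\Pi$ be a finite nonempty family of paths. Suppose that every path in $\Pi$ visits every column of a set $K$ after its first vertex. Then
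\[
\qE\max_{\pi\in\Pi}W(\pi)\le\qE\max_{\pi\in\Pi}Y(\pi)-\sum_{x\in K}(1-\mu_x).
\]
\end{lem}

\begin{proof}
Let $\pi$ be the set of non-initial vertices of a path in $\Pi$ that maximizes $W$. This set is almost surely unique, and
\[
\max_\Pi Y\ge\max_\Pi W+\sum_{(x,k)\in\pi}(1-\mu_x)Y(x,k).
\]
Given the other weights, $1_{\{u\in\pi\}}$ is nondecreasing in $Y(u)$. Therefore $\qE[Y(u)1_{\{u\in\pi\}}]\ge\qP(u\in\pi)$. These probabilities sum to at least one over each column of $K$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pplateau}]
Fix $\delta>0$ and $\ell\ge2$. Almost surely there are $\ell$ consecutive columns on which $\mu_x\ge1-\delta$. By \eqref{Emlow}, $\liminf m(0,0;k)/k\ge(1-\delta)\lambda_\ell$. Fatou's lemma then gives $\gamma(0)=2$.

Lemma \ref{Lcomp} with $K=[1,x]$ gives $\gamma(v)\le2-|v|\,\rE(1-\mu_0)$, which is the lower bound on $\kappa$. By concavity,
\begin{equation}\label{Ecorner}
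\gamma(v)\le2-\kappa|v|,
\end{equation}
and letting $v\uparrow1$ shows that $\kappa\le2-\rE\mu_0$. Taking $v=0$ in \eqref{Eflux} gives $f\le\frac14$. Equality holds exactly when $\gamma(v)\le2-2(1-2\rho)v$ for all $v$, that is, when $2|1-2\rho|\le\kappa$.
\end{proof}

\section{Stationary states}\label{S4}

The current of a state $\nu$ is $j(\nu)=\int r_0\,\eta(0)(1-\eta(1))\,d\nu$. The number of jumps across a bond is dominated by a Poisson variable, so Proposition \ref{Phydro} also holds in mean. In particular, a stationary state of density $\rho$ has current $f(\rho)$.

\begin{lem}\label{Lmix}
\begin{enumerate}
\item[(a)] Every stationary state is a mixture of stationary states that have a density.
\item[(b)] Start from a state of density $\rho$, and let $\nu$ be a limit point of the time averages of the law of the process. Then $\nu$ is stationary and $\varrho\in[\rho_-,\rho_+]$ holds $\nu$-almost surely.
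\end{enumerate}
\end{lem}

\begin{proof}
The variable $\varrho$ is translation invariant and is conserved by the dynamics. So if $\nu$ is stationary and $\phi\ge0$ is bounded, then $\phi(\varrho)\,d\nu$ is invariant under both translations and the dynamics. Its first marginal is translation invariant and absolutely continuous with respect to the ergodic measure $\rP$, and hence is a multiple of $\rP$. Thus almost all conditional laws of $\nu$ given $\varrho$ are stationary states. This proves (a).

In (b), $\nu$ is stationary by the Feller property, $\int\varrho\,d\nu=\rho$, and $j(\nu)=f(\rho)$ by Proposition \ref{Phydro}. Part (a) gives $j(\nu)=\int f(\varrho)\,d\nu$. The claim follows from equality in Jensen's inequality.
\end{proof}

In the \emph{basic coupling}, several configurations evolve with the same rates and clocks. A \emph{stationary coupling} is a joint law of the rates and the configurations that is invariant under translations and under this evolution. Any finite collection of stationary states has one: take the configurations conditionally independent given $r$, and pass to a limit of time averages.

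Call a site a \emph{discrepancy} if the configurations do not all agree there. We use the following observation twice:
\begin{quote}
Two consecutive discrepancies become adjacent within unit time with positive probability, without changing their types.
\end{quote}
Indeed, each site between them is either occupied in all configurations or vacant in all of them. Take the occupied ones in order from right to left, and move each to the right until it has passed the right discrepancy. Then move the left discrepancy through the remaining vacancies. This prescribes a finite sequence of rings. With positive probability, these are the only rings on the bonds touching the interval between the two discrepancies.

The first application is Liggett's argument \cite{Lig}.

\begin{lem}\label{Lorder}
Under a stationary coupling of two configurations, almost surely $\eta\le\xi$ or $\xi\le\eta$.
\end{lem}

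\begin{proof}
Otherwise there are, with positive probability, consecutive discrepancies of opposite signs. By the observation and stationarity, such a pair is adjacent with positive probability. An adjacent pair annihilates at rate at least one, and discrepancies are never created. Their density would then strictly decrease, contrary to stationarity.
\end{proof}

The second application is the key step.

\begin{lem}\label{Lthree}
If there are stationary states of densities $\rho_1<\rho_2<\rho_3$, then
\[
\frac{f(\rho_2)-f(\rho_1)}{\rho_2-\rho_1}>\frac{f(\rho_3)-f(\rho_2)}{\rho_3-\rho_2}.
\]
\end{lem}

\begin{proof}
By Lemma \ref{Lorder}, a stationary coupling of the three states satisfies $\xi^1\le\xi^2\le\xi^3$. Call the particles of $\xi^2-\xi^1$ type $A$, and those of $\xi^3-\xi^2$ type $B$. Their densities and net currents are
\[
\rho_A=\rho_2-\rho_1,\quad\rho_B=\rho_3-\rho_2,\quad j_A=f(\rho_2)-f(\rho_1),\quad j_B=f(\rho_3)-f(\rho_2).
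\]
A ring exchanges the contents of two sites when the left one has higher priority. The order of priority is: particle of $\xi^1$, type $A$, type $B$, vacancy. Let $u$ be the mean rate at which a given bond turns $AB$ into $BA$. Both types have positive density, so some $A$ has a $B$ as the next discrepancy to its right. The observation above gives $u>0$.

Let $N_L$ be the number of pairs $1\le x<y\le L$ with an $A$ at $x$ and a $B$ at $y$. We compute its mean rate of change, which is zero by stationarity.

A ring inside $[1,L]$ changes $N_L$ only if it turns $AB$ into $BA$, and then $N_L$ decreases by one. These rings contribute $-u(L-1)$.

A ring of the bond $(0,1)$ changes $N_L$ by the change in $1_{\{A\text{ at }1\}}$ times the number of $B$'s in $[2,L]$. That number is $\rho_BL+o(L)$ in $L^1$, and the rates are bounded. So these rings contribute $j_A\rho_BL+o(L)$. In the same way, the bond $(L,L+1)$ contributes $-j_B\rho_AL+o(L)$.

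Dividing by $L$ and letting $L\to\infty$ gives
\[
j_A\rho_B-j_B\rho_A=u>0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tstates}]
(a) Lemma \ref{Lmix}(b), applied to Bernoulli initial data, produces a stationary state at each extreme density. Two stationary states of the same density have an ordered coupling. By the ergodic theorem, the two configurations then coincide, which gives uniqueness. If $\rho$ is not extreme, a stationary state of density $\rho$ would contradict Lemma \ref{Lthree} applied to $\rho_-<\rho<\rho_+$. The statement about mixtures is Lemma \ref{Lmix}(a).

(b) Couple $\eta_t$ with stationary processes $\xi_t^\pm$ of laws $\nu_{\rho_\pm}$, taking the initial configurations conditionally independent given $r$. The density of discrepancies $d(t)=\mathbb{P}(\xi^-_t(0)>\eta_t(0))$ is nonincreasing. Consider a limit point of the time averages of $(r,\xi^-,\eta)$. It is ordered by Lemma \ref{Lorder}, and $\varrho(\eta)\ge\rho_-$ by Lemma \ref{Lmix}(b). Hence $\xi^-\le\eta$ almost surely under this limit, and so $d(t)\to0$. Similarly, $\mathbb{P}(\eta_t(0)>\xi_t^+(0))\to0$.

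It follows that $\varrho\in[\rho_-,\rho_+]$ almost surely under any limit point $\nu$ of the law of $(r,\eta_t)$. Lemma \ref{LA2} shows that $\nu$ is stationary. By (a), it is a mixture of $\nu_{\rho_-}$ and $\nu_{\rho_+}$. The weights are determined by $\int\eta(0)\,d\nu=\rho$.
\end{proof}

\section{The capacity of a strip}\label{S5}

We show that $\lambda(I)$ can be close to $2$ only if $I$ contains a long stretch that is almost free of fast bonds. The difficulty is that a path might profit by switching between shorter stretches. We therefore work at a time scale $k_0$ with $\ell^{3/2}\ll k_0\ll\ell^2$. At this scale, the loss $3k_0/\ell$ from confinement to $\ell$ columns exceeds the fluctuations, but is less than the cost of crossing order $\ell$ fast bonds.

Let $k_1$ be the smallest even integer above $\ell^{1.75}$, let $N_1=\lceil\ell^{0.15}\rceil$, and put $k_0=N_1k_1\sim\ell^{1.9}$.

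\begin{lem}\label{Lhom}
Fix $\eps>0$. If $|I|=\ell$ and $\ell$ is large, then
\[
\qP\Big(X^\circ_I(k_0)>\Big(2-\frac{3-\eps}{\ell}\Big)k_0\Big)\le\exp(-\ell^{0.005}).
\]
\end{lem}

\begin{proof}
Write $X=X_I^\circ(k_1)$. We first bound its mean. Let $h$ be the smallest even integer above $\ell^{0.95}$, and let $k_2=h\lceil\ell^{0.35}\rceil\sim\ell^{1.3}$. Let $I^+$ be $I$ extended by $h$ columns on each side.

Any two even columns $x,y\in I$ are joined by a sequence of $k_2/h$ moves between even columns of $I$, each of length at most $2\ell^{0.65}$. An $h$-step path starting in $I$ stays in $I^+$. Applying \eqref{Emean} to each move gives
\[
m^\circ_{I^+}(x,y;k_2)\ge2k_2-C\ell^{0.35}\big(\ell^{1.3}/h+h^{1/3}\big)\ge2k_2-C\ell^{0.7}.
\]
By \eqref{Emax}, the minimum of these passage times over $x$ and $y$ also has mean at least $2k_2-C\ell^{0.7}$.

Attach such connecting paths to both ends of an optimal $k_1$-step path in $I$, so that the result begins and ends in a fixed column. Then \eqref{Emlow} gives
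\[
\qE X+4k_2-C\ell^{0.7}\le\lambda_{\ell+2h}(k_1+2k_2)\le\lambda_{\ell+2h}k_1+4k_2.
\]
Since $k_1/\ell\sim\ell^{0.75}$ and $h=o(\ell)$, we obtain
\begin{equation}\label{EXmean}
\qE X\le\Big(2-\frac{3-\eps/2}\ell\Big)k_1.
\end{equation}

Next we bound the variance. We have $\qE X\ge\lambda_\ell k_1\ge2k_1-3k_1/\ell$. Together with \eqref{Eplus}, this gives
\[
\qE|X-\qE X|=2\,\qE(X-\qE X)_+\le C\ell^{0.75}.
\]
Put $b=\ell^{0.88}$. By \eqref{Econc}, $\qP(|X-\qE X|>b)\le2\exp(-c\ell^{0.01})$, and this event contributes $o(1)$ to the variance. Hence $\operatorname{Var}X\le Cb\,\ell^{0.75}=C\ell^{1.63}$.

The variable $X_I^\circ(k_0)$ is at most a sum of $N_1$ independent copies of $X$. Apply Bernstein's inequality to the copies of $\min(X-\qE X,b)$, with deviation $s=\eps k_0/(2\ell)$. Here $s^2\ge c\ell^{1.8}$, while $N_1\operatorname{Var}X+bs\le C\ell^{1.78}$. In view of \eqref{EXmean}, the probability in the lemma is at most $\exp(-c\ell^{0.02})+2N_1\exp(-c\ell^{0.01})$.
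\end{proof}

Call an interval $K$ of columns a \emph{$\delta$-clearing} if $\sum_{x\in K}(1-\mu_x)<\delta|K|$. The next proposition is deterministic in the rates and uniform in the length of $I$.

\begin{prop}\label{Pclear}
Given $\delta,\eps>0$, there is $\ell_0$ with the following property. If $\ell\ge\ell_0$ and the finite interval $I$ contains no $\delta$-clearing of $\ell$ columns, then $\lambda(I)\le2-(3-\eps)/\ell$.
\end{prop}

\begin{proof}
Put $a=(2-(3-\eps/2)/\ell)k_0$. For even $x\in I$, let $M_x$ be the largest weight of a $k_0$-step path in $I$ from $(x,0)$. We divide these paths into two classes.

The paths that stay within $\ell$ consecutive columns are covered by $\ell$ strips. By Lemma \ref{Lhom}, the probability that one of them has weight above $a$ is at most $\ell\exp(-\ell^{0.005})$.

Every other path visits, after its first vertex, all columns of some interval $K\subset I$ with $|K|=\ell$. There are at most $2k_0+1$ possible intervals. For each one, Lemma \ref{Lcomp} and \eqref{Eplus} bound the mean of the largest weight by
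\[
2k_0+Ck_0^{1/3}\log\ell-\delta\ell\le a-\delta\ell/2.
\]
By \eqref{Econc}, this largest weight exceeds $a$ with probability at most $2\exp(-c\ell^{0.1})$.

Altogether, $\qP(M_x>a)\le\exp(-\ell^{0.004})$ for large $\ell$. Now take $\theta=\ell^{-0.9}\log^2\ell$. Summing \eqref{Emgf} over endpoints gives $\qE e^{2\theta(M_x-a)}\le\exp(C\log^2\ell)$. By the Cauchy--Schwarz inequality,
\[
\qE e^{\theta(M_x-a)}\le1+\exp\big\{\tfrac12(C\log^2\ell-\ell^{0.004})\big\}\le2.
\]
Cut a path of $Nk_0$ steps at the levels $k_0,2k_0,\dots$ and sum over its columns there. Each column has at most $k_0+1$ possible values given the previous one, and different ranges of levels are independent. Therefore
\[
\qE e^{\theta X_I(Nk_0)}\le|I|\,(2k_0+2)^Ne^{\theta aN}.
\]
Jensen's inequality and $N\to\infty$ give $\lambda(I)\le a/k_0+\log(2k_0+2)/(\theta k_0)$. The last term is $O(1/(\ell\log\ell))$.
\end{proof}

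For the rest of the paper, apart from the appendix, we assume \eqref{Eatom}. Since $\rE e^{-s(1-\mu_0)}\downarrow p$ as $s\to\infty$, the exponential Markov inequality shows that for each $\eps>0$ there is $\delta>0$ such that
\begin{equation}\label{Eclear}
\rP([1,\ell]\text{ is a $\delta$-clearing})\le e^{-(\beta-\eps)\ell}\qquad\text{for all }\ell.
\end{equation}

\begin{cor}\label{Clam}
Almost surely, $\lambda([1,N])$ and $\lambda([-N,N])$ are both $2-(3\beta+o(1))/\log N$.
\end{cor}

\begin{proof}
Fix a small $\eps>0$ and take $\ell=\lceil\log N/(\beta-2\eps)\rceil$. By \eqref{Eclear}, the probability that $[-N,N]$ contains a $\delta$-clearing of $\ell$ columns is at most $CN^{-c}$. This is summable along powers of two. Proposition \ref{Pclear} and monotonicity in $N$ give the upper bound on $\lambda$.

For the lower bound, take $\ell=\lfloor(1-\eps)\beta^{-1}\log N\rfloor$. The probability that $[1,N]$ contains no run of $\ell$ columns of rate one is at most $(1-p^\ell)^{\lfloor N/\ell\rfloor}$, which is summable. When there is such a run, $\lambda([1,N])\ge\lambda_\ell$.
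\end{proof}

Since $J_N=1/(2\lambda([1,N]))$, this proves \eqref{EJN}. We prove \eqref{EGn} in Section \ref{S7}.

\section{Left tail estimates}\label{S6}

\begin{proof}[Proof of Theorem \ref{Tleft}]
Fix a small $\xi>0$, and take $\delta$ from \eqref{Eclear} with $\xi$ in place of $\eps$. Let $\ell=\lfloor(6-3\xi)/\eps\rfloor$, and let $H$ be the event that $[-n,n]$ contains no $\delta$-clearing of $\ell$ columns. This is an intersection of decreasing events in $(\mu_x)$, so Harris's inequality gives
\[
\rP(H)\ge(1-e^{-(\beta-\xi)\ell})^{2n+1}.
\]
For small $\eps$, Proposition \ref{Pclear} and \eqref{Emlow} show that on $H$,
\[
\qE G(n,n)\le1+4n-\frac{(6-2\xi)n}{\ell}\le1+4n-\frac{6-2\xi}{6-3\xi}\,\eps n.
\]
By \eqref{Econc}, $\qP(G(n,n)\le(4-\eps)n)\to1$ uniformly on $H$. Hence $\mathbb{I}^+(\eps)\le-2\log(1-e^{-(\beta-\xi)\ell})$.

For the other bound, let $\ell=\lceil(6+\xi)/\eps\rceil$ and $q=\xi/(6+\xi)$. Then $2\lambda_\ell\ge4-\eps+q\eps$. Suppose that $[1,q\eps n/8]$ contains a run of $\ell$ columns of rate one. Consider paths that go straight to this run, stay in it, and then return. By \eqref{Emlow},
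\[
\qE G(n,n)\ge(4-\eps+q\eps/2)n-8\ell-4.
\]
For large $n$, \eqref{Econc} then gives $\qP(G(n,n)\le(4-\eps)n)\le2\exp(-cq^2\eps^2n)$, with $c$ an absolute constant. The probability that there is no such run is at most $(1-p^\ell)^{\lfloor q\eps n/(8\ell)\rfloor}$. Therefore
\[
\mathbb{I}^-(\eps)\ge\min\{cq^2\eps^2,\ q\eps p^\ell/(8\ell)\}.
\]
Take logarithms in both bounds, multiply by $\eps$, and let $\eps\downarrow0$ and then $\xi\downarrow0$.
\end{proof}

\section{Wandering of geodesics}\label{S7}

Put $\Lambda(y)=\lambda([-y,y])$. For even $k$, let $D(k)$ be the maximum of $|x|$ on the geodesic for $T_k$, so that $D_n=D(2n-2)$. We show that $D(k)$ nearly maximizes $k\Lambda(y)-2\kappa y$. The first lemma shows that $\lambda(I)$ is nearly attained on a short interval. The second identifies the cost of travel.

\begin{lem}\label{Lloc}
For every finite $I$ with $|I|\ge2$ and every even $\tau\ge2$, there is an interval $K\subset I$ with $|K|\le2\tau+1$ and $\lambda(K)\ge\lambda(I)-C\tau^{-1/2}\log|I|$.
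\end{lem}

\begin{proof}
By \eqref{Emax},
\[
\lambda(I)\tau\le\qE X_I(\tau)\le\max_{x,y}m_I(x,y;\tau)+C\sqrt\tau\log|I|.
\]
For a maximizing pair $x,y$, let $K=I\cap[x-\tau,x+\tau]$. Then $m_I(x,y;\tau)=m_K(x,y;\tau)\le\lambda(K)\tau+1$.
\end{proof}

For $L\ge1$, let $B_j=[jL,(j+1)L]$ and
\[
Z_j=\sup_\tau\big\{m_{B_j}(jL,(j+1)L;\tau)-2\tau\big\},
\]
where the supremum is over $\tau\ge L$ with the parity of $L$.

\begin{lem}\label{Lcross}
We have $-2L\le Z_j\le0$ and $\rE Z_j\le-\kappa L$.
\end{lem}

\begin{proof}
The first claim follows by taking $\tau=L$, and from \eqref{Emean}. For the second, restrict the supremum to $\tau\le A$. Let $\tau_j$ be the smallest maximizer and $w_j$ the corresponding mean passage time. The pairs $(\tau_j,w_j)$ are bounded, stationary and $1$-dependent.

Fix $\eps>0$, and choose integers $n_N\sim(\rE\tau_0+\eps)N$ with the parity of $NL$. With probability tending to one, $\sum_{j<N}\tau_j\le n_N$. On this event, concatenation and the nonnegativity of the weights give $m(0,NL;n_N)\ge\sum_{j<N}w_j$. On the other hand, \eqref{Ecorner} gives $\rE\,m(0,NL;n_N)\le2n_N-\kappa NL$. Dividing by $N$, we find that $\rE(w_0-2\tau_0)\le2\eps-\kappa L$. Let $\eps\downarrow0$ and $A\to\infty$.
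\end{proof}

\begin{prop}\label{Pvar}
Fix $\eps\in(0,\kappa)$. Almost surely, for all large even $k$,
\begin{align}
T_k&\ge k\Lambda(y)-2(\kappa+\eps)y-k\log^{-8}k\qquad\text{for all integers }1\le y\le k/\log k,\label{EL}\\
T_k&\le k\Lambda(D(k))-2(\kappa-\eps)D(k)+k\log^{-8}k.\label{EU}
\end{align}
\end{prop}

\begin{proof}
Let $L$ be the smallest even integer above $\log^{20}k$. By \eqref{Econc} and the Borel--Cantelli lemma, almost surely for large $k$,
\begin{equation}\label{Eunif}
|T_I(u,v)-\qE T_I(u,v)|\le C\sqrt\tau\log k.
\end{equation}
This holds simultaneously for all intervals $I\subset[-k,k]$ and all $u,v\in I\times[0,k]$ that are joined by a $\tau$-step path in $I$.

\emph{Lower bound.} Choose an odd $M\ge3$ with $\gamma(1/M)\ge2-(\kappa+\eps/2)/M$. Apply the subadditive ergodic theorem to the quenched means in the directions $(\pm1,M)$. It gives an almost surely finite $C_r$ such that
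\[
m(0,z;M|z|)\ge(2M-\kappa-\eps)|z|-C_r\qquad\text{for all }z\in\Z.
\]
Given $y$, Lemma \ref{Lloc} provides $K\subset[-y,y]$ with $|K|\le2L+1$ and $\lambda(K)\ge\Lambda(y)-C\log^{-9}k$. Pick $z\in K$. Travel to $z$ in $M|z|$ steps, stay in $K$ for $k-2M|z|$ steps, and return. Using \eqref{Emup}, \eqref{Emlow} and $\lambda(K)\le2$, we get
\[
m(0,0;k)\ge k\lambda(K)-2(\kappa+\eps)y-8|K|-2C_r-1.
\]
Together with \eqref{Eunif}, this gives \eqref{EL}.

\emph{Upper bound.} Write $D=D(k)$ and $N=\lfloor D/L\rfloor$. Suppose that the geodesic reaches column $+D$; the other case is symmetric. For each $0\le j<N$, the geodesic contains a crossing of $B_j$ inside $B_j$ on its way out, and another on its way back. These $2N$ subpaths do not overlap. What remains consists of at most $2N+1$ subpaths in $[-D,D]$.

Put $d=2-\Lambda(D)$ and $d_j=2-\lambda(B_j)$, so that $d_j\ge d>0$. By \eqref{Emup}, the mean passage time for a $\tau$-step crossing of $B_j$, in either direction, is at most
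\[
\min\{2\tau+Z_j,\ (2-d_j)\tau\}+1\le\Lambda(D)\tau+\Big(1-\frac d{d_j}\Big)Z_j+1.
\]
Here we bounded the minimum by a convex combination. Each remaining subpath of $\tau$ steps has a mean passage time of at most $\Lambda(D)\tau+1$. By the Cauchy--Schwarz inequality, the errors \eqref{Eunif} add up to at most $C\sqrt{(4N+1)k}\,\log k\le Ck\log^{-9}k$. Hence
\begin{equation}\label{EU2}
T_k\le k\Lambda(D)+2\sum_{j<N}\Big(1-\frac d{d_j}\Big)Z_j+Ck\log^{-9}k.
\end{equation}
The sum is nonpositive, so \eqref{EU} follows if $D\le\sqrt k$.

Suppose that $D>\sqrt k$. Then $d=O(1/\log k)$ by Corollary \ref{Clam}. Put $Z_j'=Z_j1\{d_j\ge\log^{-1/2}k\}$. Uniformly in $j<N$,
\[
(1-d/d_j)Z_j\le(1-o(1))Z_j'.
\]
The variables $Z_j'$ are stationary and $1$-dependent, with values in $[-2L,0]$. By Corollary \ref{Clam}, $d_0\log L\to3\beta$ in probability, so the indicator equals one with probability tending to one. Lemma \ref{Lcross} then gives $\rE Z'_j\le-(\kappa-o(1))L$.

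Apply Hoeffding's inequality to the even and odd $j$ separately, and use the Borel--Cantelli lemma. Almost surely, for large $k$ and all $N\ge\sqrt k/L-1$,
\[
\sum_{j<N}Z'_j\le-(\kappa-\eps/2)NL.
\]
Since $NL\ge D-L$, inserting this in \eqref{EU2} proves \eqref{EU}.
\end{proof}

\begin{proof}[Proof of \eqref{EGn} and Theorem \ref{Twander}]
Use \eqref{EL} with $y=\lfloor k/\log^2k\rfloor$, and \eqref{EU} with $\Lambda(D(k))\le\Lambda(k)$. Corollary \ref{Clam} gives
\begin{equation}\label{ETk}
T_k=2k-(3\beta+o(1))\,\frac k{\log k},
\end{equation}
which is \eqref{EGn}. Substituting this back into \eqref{EU} shows that
\[
D(k)=o(k/\log k)\qquad\text{and}\qquad2-\Lambda(D(k))\le\frac{3\beta+o(1)}{\log k}.
\]
By Corollary \ref{Clam}, the second bound forces $D(k)\ge k^{1-o(1)}$.

To prove \eqref{Esum}, put
\[
k(s)=2\lfloor e^s/2\rfloor,\qquad\psi(s)=2-\frac{T_{k(s)}}{k(s)},\qquad\Delta(s)=\frac{D(k(s))}{k(s)}.
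\]
Fix a real $h\ne0$. Apply \eqref{EU} at $k(s)$, apply \eqref{EL} at $k(s+h)$ with $y=D(k(s))$, and eliminate $\Lambda(y)$. Since $\eps$ is arbitrary, we obtain, as $s\to\infty$,
\begin{equation}\label{Ediff}
\psi(s)-\psi(s+h)\ge\big(2\kappa(1-e^{-h})-o(1)\big)\Delta(s)-3s^{-8}.
\end{equation}
By \eqref{ETk}, $s\psi(s)\to3\beta$. A change of variables therefore gives, for a fixed large $s_0$,
\begin{align*}
\int_{s_0}^Ss^2\big(\psi(s)-\psi(s+h)\big)\,ds
&=\int_{s_0}^S(2hs-h^2)\psi(s)\,ds-\int_S^{S+h}(s-h)^2\psi(s)\,ds+O(1)\\
&=(3\beta h+o(1))S.
\end{align*}
Multiply \eqref{Ediff} by $s^2$ and integrate. The number $3\beta h/(2\kappa(1-e^{-h}))$ is an upper bound for the $\limsup$ of $S^{-1}\int_{s_0}^Ss^2\Delta(s)\,ds$ when $h>0$, and a lower bound for its $\liminf$ when $h<0$. Letting $h\to0$, we conclude that
\[
\lim_{S\to\infty}\frac1S\int_{s_0}^Ss^2\Delta(s)\,ds=\frac{3\beta}{2\kappa}.
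\]
The range of $s$ on which $k(s)=2n-2$ has length asymptotic to $1/n$. On that range, $s\sim\log n$ and $\Delta(s)\sim D_n/(2n)$. This gives \eqref{Esum}.
\end{proof}

\appendix

\section{Strips and limit points}\label{A}

\begin{lem}\label{LA1}
The limit $\lambda(I)$ exists and satisfies \eqref{Emup}--\eqref{Elam}. Moreover $J_N=1/(2\lambda([1,N]))$.
\end{lem}

\begin{proof}
The sequence $\qE X_I(k)$ is subadditive over even $k$, so the limit exists and equals the infimum. By \eqref{Eplus}, it is at most $2$. The sequence $m_I(x,x;k)$ is superadditive and is at most $\qE X_I(k+2)$. This gives the upper bound in \eqref{Emlow}.

For the lower bound, note that every vertex of the strip can be reached from column $x$ within $|I|$ steps. We can therefore extend an optimal path with free endpoints so that it starts and ends in column $x$. This gives $m_I(x,x;k)\ge\lambda(I)(k-2|I|-4)$, which is enough.

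Reversing the levels shows that $m_I(x,y;k)+\mu_x=m_I(y,x;k)+\mu_y$. Hence
\[
2m_I(x,y;k)-1\le m_I(x,x;2k)\le2\lambda(I)k,
\]
and \eqref{Emup} follows.

The last-passage recursion restricted to $I$ is the recursion for the jump times of the open TASEP with bonds $I$. Each vertex in column $x$ is a jump across the bond $(x,x+1)$, so each bond makes one jump for every two levels. The stationary current is therefore $1/(2\lambda(I))$. With $\ell$ bonds of rate one, including the entry and the exit, this current is $(\ell+1)/(4\ell-2)$ \cite{DEHP}. This is \eqref{Elam}.
\end{proof}

The last lemma is a case of a theorem of Mountford \cite{Mou}; see also \cite{RV}. We recall the argument, since it must be uniform in the rates.

\begin{lem}\label{LA2}
From any initial state, every weak limit point of the law of $(r,\eta_t)$ as $t\to\infty$ is stationary.
\end{lem}

\begin{proof}
Fix $s>0$ and a local function $\phi$ of $\eta$. By the Feller property, it suffices to show that $\qE\phi(\eta_{t+s})-\qE\phi(\eta_t)\to0$, uniformly in the rates and the initial configuration. For $K\ge1$, set
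\[
a(u)=\frac{s}{(t-u+K)\log(1+t/K)},\qquad0\le u\le t.
\]
Then $\int_0^ta=s$, and $a\le1$ for large $t$. If all clocks are sped up by the factor $1+a(u)$ at time $u$, the configuration at time $t$ has the law of $\eta_{t+s}$.

Traced backward from time $t$, the interval of sites that can influence $\phi$ grows at rate at most $2R$ at each end. So it stays inside the cone $|x|<K+4R(t-u)$ with probability $1-o(1)$ as $K\to\infty$, uniformly in $t$. Up to this error, we may speed up only the clocks that touch the cone. The relative entropy of the resulting clocks with respect to the original ones is at most
\[
C\int_0^ta(u)^2(t-u+K)\,du=\frac{Cs^2}{\log(1+t/K)}.
\]
Apply Pinsker's inequality, and let $t\to\infty$ and then $K\to\infty$.
\end{proof}

\end{document}
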